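\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title{A strong failure of Haken's Theorem for tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scharlemann showed that a Heegaard surface can be aligned with any given sphere. For a torus, we show that the failure of alignment can cost a factor of almost two. There are closed $3$-manifolds in which Dehn twisting along a torus yields infinitely many genus $g$ splittings, any two of which need almost $g$ stabilizations to become isotopic. The same construction shows that Heegaard genus can be almost doubled by a degree one map, by mutation along a torus, and by a homotopy equivalence between manifolds with torus boundary.
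\end{abstract}

\maketitle

Haken's Theorem \cite{Ha}, in the strong form proved by Scharlemann \cite{Sc}, says that a Heegaard surface can be isotoped to meet a prescribed sphere in at most one circle. Cutting, regluing and twisting along spheres can therefore be carried out on any Heegaard splitting. Nothing so exact holds for tori. Genus can drop when manifolds are glued along an annulus or a torus \cite{Mo}, \cite{SW}, and twisting along a torus can produce infinitely many splittings of one genus \cite{BD}.

One might still hope that the damage is slight. The twisted splittings of \cite{BD} lie in Seifert fibered spaces, where a single stabilization makes them isotopic \cite{Sch}. More generally, Derby-Talbot \cite{DT} bounds the number of stabilizations needed to undo a twist along a separating torus in terms of the number of annuli in which the torus meets a handlebody. Here we show that this hope fails by a factor of two. For stabilization, two is the largest factor known for any pair of splittings \cite{HTT}, and it is an open question whether $g$ stabilizations always suffice for splittings of genus $g$. \emph{We do not settle that question.} We show that if the answer is yes, then the bound is asymptotically attained by a single Dehn twist, and by infinitely many splittings at once.

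The paper is organized as follows. Section \ref{sect:intro} states the results and reviews thin position. Section \ref{sect:blocks} constructs building blocks that no small incompressible surface can enter, and Section \ref{sect:build} assembles them and exhibits small Heegaard splittings. The lower bound occupies Sections \ref{sect:thin} through \ref{sect:ties}, and the theorems are deduced in Section \ref{sect:final}. Section \ref{sect:picture} describes the mechanism informally and can be read directly after Section \ref{sect:build}.

\section{Introduction and Review} \label{sect:intro}

Manifolds and surfaces are compact and orientable, apart from covering spaces. Homology has $\ZZ/2$ coefficients, and $h_q$ is the dimension of $H_q$. We write $g(M)$ for the Heegaard genus of $M$. An isotopy between Heegaard surfaces is allowed to exchange their sides.

\begin{thm} \label{thm:twist}
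For each $\delta>0$ there is a closed irreducible $3$-manifold $M$ and a Dehn twist $\tau$ along an incompressible torus in $M$ with this property: if $H$ is \emph{any} Heegaard surface of genus at most $(2-\delta)g(M)$, then the surfaces $\tau^n(H)$, $n \in \ZZ$, are pairwise non-isotopic.
\end{thm}

\begin{cor}
$M$ has infinitely many Heegaard surfaces of minimal genus $g$, any two of which need more than $(1-\delta)g$ stabilizations to become isotopic.
\end{cor}

Hass, Thompson and Thurston \cite{HTT} found splittings that need $g$ stabilizations to exchange their two sides. When sides are ignored, as they are here, Bachman \cite{Ba3}, Johnson \cite{Jo1} and Takao \cite{Ta} found pairs that need about $g/2$. In the other direction, Johnson \cite{Jo2} gives the upper bound $\frac32 p+2q-1$ for the genus of a common stabilization of splittings of genera $p$ and $q$.

It has long been asked whether a degree one map $M' \to N$ forces $g(M') \geq g(N)$; see \cite{BW} and \cite{Li} for the history and for cases in which it does. The inequality can fail by the same factor.

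\begin{thm} \label{thm:double}
For each $\delta>0$ there are irreducible $3$-manifolds as follows.
\begin{enumerate}
\item Closed manifolds $M'$, $N$ and a degree one map $M' \to N$, with $g(N) > (2-\delta)g(M')$.
\item Closed manifolds $M$, $N$ with $g(N) > (2-\delta)g(M)$, where $N$ is obtained by cutting $M$ along an incompressible torus and regluing by $-\mathrm{id}$.
\item Homotopy equivalent manifolds $M^\circ$, $N^\circ$, each bounded by incompressible tori, with $g(N^\circ) > (2-\delta)g(M^\circ)$.
\end{enumerate}
\end{thm}

Our examples are toroidal, and we do not prove that $2$ is the best possible constant in Theorem \ref{thm:double}.

\medskip

We now review what is needed from thin position. A \emph{generalized Heegaard splitting} $\calH$ of a closed manifold $Z$ consists of disjoint closed connected co-oriented surfaces, the \emph{thin levels}, which cut $Z$ into \emph{chambers}, together with a Heegaard surface, the \emph{thick level}, in each chamber $R$. The thick level separates $\bdd_-R$, where the co-orientation points into $R$, from the rest $\bdd_+R$ of $\bdd R$. It is required that the chambers can be given distinct \emph{heights} so that each thin level points from a lower chamber to a higher one. We fix such heights.

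The \emph{genus} $g(\calH)$ is the genus of the Heegaard splitting obtained by amalgamation. It is at least the genus of every thick or thin level. The thick level of $R$ describes $R$ as a collar of $\bdd_-R$ with handles attached, and $g(\calH)-1$ is the total number of $2$-handles minus the total number of $3$-handles. So the Morse inequalities give
\begin{equation} \label{eq:morse}
g(\calH)-1 \ \geq\ \sum_R \big( h_2(R,\bdd_-R) - h_3(R,\bdd_-R) \big).
\end{equation}

A \emph{weak reduction} of $\calH$ compresses a thick level along disjoint disks on its two sides, creating new thick and thin levels, and then discards trivial spheres and redundant parallel levels \cite{CG}, \cite{ST}, \cite{Ba1}. Destabilization is a special case. An incompressible thin level survives every weak reduction, up to isotopy.

The \emph{disk complex} of a surface has a vertex for each isotopy class of compressing disks and a simplex for each disjoint family. The \emph{index} of the surface \cite{Ba2} is $0$ if this complex is empty, and is otherwise the least $n$ for which its $\pi_{n-1}$ is non-trivial. Strongly irreducible surfaces have index $1$, and Bachman's critical surfaces have index $2$. Call $\calH$ \emph{tight} if its thin levels are incompressible and each thick level has index at most $2$ in its chamber.

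\begin{thm}[Scharlemann--Thompson, Bachman] \label{thm:sog}
Let $Z$ be a closed irreducible manifold that contains an incompressible torus.
\begin{enumerate}
\item Each genus $g$ Heegaard splitting of $Z$ can be weakly reduced to a tight generalized splitting of genus at most $g$ whose thick levels are strongly irreducible.
\item Suppose $\calH$ and $\calH'$ are obtained in this way from genus $g$ splittings that are isotopic, sides preserved. Then there is a sequence $\calH = \calH_0, \dots, \calH_n = \calH'$ of tight generalized splittings of genus at most $g$ in which any two consecutive terms can be weakly reduced to a common generalized splitting.
\end{enumerate}
\end{thm}

Part (1) is in \cite{ST}. The terms in part (2) are the ends and the maximal terms of what Bachman calls an irreducible sequence of generalized splittings. Their tightness is proved in \cite{Ba1} and the genus bound in \cite{Ba3}. We also need the following.

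\begin{thm}[{Bachman \cite[Theorem 3.7]{Ba2}}] \label{thm:index}
Let $H$ be a surface of index $n$ and $F$ an incompressible surface in an irreducible manifold $R$. Then $H$ can be isotoped so that $H - \eta(F)$ has index at most $n$ in $R - \eta(F)$.
\end{thm}

Here $\eta$ denotes an open regular neighborhood. The strategy of combining these two theorems with complicated gluing maps is Bachman's \cite{Ba3}. In his examples the gluing surfaces become thin levels. In ours the torus is crossed by the thin levels, and the invariant comes from the way they cross it.

\section{Blocks with no small surfaces} \label{sect:blocks}

\begin{defin}
Let $\Sigma$ be a connected surface of genus at least $3$ with a positive even number of boundary circles. Attach $2$-handles to $\Sigma \times [0,1]$ along disjoint circles in $\Sigma \times \{0\}$ of two kinds: one or more \emph{plain} circles, whose union is non-separating, and any number of circles that each cut off a pair of pants containing two components of $\bdd \Sigma$. The surgery turns $\Sigma \times \{0\}$ into annuli, called \emph{arches}, and one further component. We require that component to be either a sphere, which is then capped with a ball, or a surface of genus at least $2$ with non-empty boundary, called the \emph{face}. The result is a \emph{half-block}.

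A \emph{block} $Y = C_- \cup_\psi C_+$ is a lower and an upper half-block, glued along $\Sigma \times \{1\}$ by a homeomorphism $\psi$.
\end{defin}

Read from the other end, a half-block is a collar of its face (or a ball), together with collars of its arches, with one $1$-handle attached for each arch and one for each plain circle. In particular no component of $\bdd\Sigma$ is null-homotopic in a half-block.

The next lemma is a variant of the distance bounds of Hartshorn \cite{Har} and Bachman--Schleimer \cite{BS}, and is proved by their method. Disks count as incompressible surfaces.

\begin{lemma} \label{lemma:rigid}
Given half-blocks $C_\pm$ on $\Sigma$ and $b>0$, the map $\psi$ can be chosen so that $Y$ is irreducible and every connected, properly embedded incompressible surface $G \subset Y$ with $\chi(G) \geq -2b$ is $\bdd$-parallel. In particular $\bdd Y$ is incompressible and $Y$ is not an $I$-bundle.
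\end{lemma}

\begin{proof}
Let $d$ be distance in the arc and curve graph of $\Sigma$, and let $\calD_\pm$ be the set of its vertices that bound disks in $C_\pm$. Adding further handles enlarges a half-block to the exterior of a trivial tangle in a handlebody. Bridge surfaces of arbitrarily high distance exist \cite{BTY}, \cite{IS}, so $\psi$ can be chosen to make $d(\calD_-,\calD_+)$ as large as we like. We bound this distance in terms of $b$, on the assumption that the conclusion fails.

Call an essential sphere, or a surface $G$ that violates the conclusion, a counterexample. Choose a counterexample $G$ with $\chi(G)$ maximal and then with $\bdd G$ crossing $\bdd \Sigma$ as few times as possible. Delete from $Y$ the faces, the arches, the centers of the balls and the cores of the $1$-handles. What remains is a product with levels $\Sigma_t$, $-1<t<1$. We may assume that $\bdd G$ is vertical in this product and that $t$ is a generic Morse function on $G$. A circle of $G \cap \Sigma_t$ that is trivial in $\Sigma_t$ is trivial in $G$, so such circles can be removed by disk exchanges when needed.

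\medskip
\textbf{Claim 1:} No arc of $G \cap \Sigma_t$ is inessential in $\Sigma_t$.

Otherwise $\bdd$-compress $G$ along the disk cut off by an outermost such arc. The result is incompressible. If all its components were $\bdd$-parallel then $G$ would be $\bdd$-parallel or compressible. So some component is a counterexample. It has fewer crossings than $G$ and no smaller Euler characteristic, a contradiction.

\medskip
\textbf{Claim 2:} $G$ meets every isotopic copy of $\Sigma' = \Sigma_0 - \eta(\bdd \Sigma_0)$.

Indeed $Y - \eta(\Sigma')$ is obtained from a collar of $\bdd Y$ by attaching $1$-handles. In it, spheres bound balls, and incompressible surfaces with boundary in $\bdd Y$ are parallel into $\bdd Y$.

\medskip
It follows that for each regular value $t$, the set $c(t)$ of vertices represented by components of $G \cap \Sigma_t$ is non-empty. It has diameter at most $1$ and moves a bounded distance at each critical value. For $t$ near $\pm 1$ it is disjoint from a meridian of a plain handle, so it is close to $\calD_\pm$.

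Suppose a component of $G \cap \Sigma_t$ is non-trivial in $\Sigma_t$ but inessential in $G$. An innermost or outermost such component gives a compressing disk or a $\bdd$-compressing disk $D$ for $\Sigma$ in one of $C_\pm$. In the second case, a compressing disk in the same half-block that meets $D$ minimally is disjoint from $D$. Either way $c(t)$ is within distance $2$ of $\calD_- \cup \calD_+$.

So if $d(\calD_-,\calD_+)$ is large, there is an interval $[s,t]$ of levels at which this does not happen, and for which $d(c(s),c(t))$ falls short of $d(\calD_-,\calD_+)$ by at most a universal constant. Call a saddle in this interval \emph{essential} if none of the level components that enter or leave it is a trivial circle. The essential saddles have disjoint neighborhoods in $G$ with essential frontier, so there are at most $-\chi(G) \leq 2b$ of them.

Let $[u,v] \subset [s,t]$ contain no essential saddle. If $G$ meets the levels in arcs, these arcs do not change their isotopy classes over $[u,v]$. If there are no arcs then, once trivial circles at levels $u$ and $v$ are removed, $G$ meets $\Sigma \times [u,v]$ in incompressible annuli. By Claim 2, one of them spans the product and has non-peripheral core. In both cases $c(u)$ and $c(v)$ share a vertex. Thus $d(c(s),c(t))$ is bounded in terms of $b$.
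\end{proof}

\section{The manifolds and their small splittings} \label{sect:build}

\subsection{The constants}
Fix a small $\eps>0$ with $1/\eps$ an integer, and put
\[ r = 4/\eps, \qquad \theta = \eps^2/(96 r^3). \]
Give $\{0,\dots,m\}$ a cyclic order, unrelated to its usual linear order. A family of pairs $(j_1,i_1), \dots, (j_s,i_s)$, with all $2s$ entries distinct, is \emph{monotone} if $j_a \mapsto i_a$ is increasing or decreasing in the linear order. It is \emph{planar} if $j_a \mapsto i_a$ preserves or reverses the cyclic order, or if no two of the pairs are interleaved in the cyclic order.

\begin{lemma} \label{lemma:scramble}
For all large $m$ there is a cyclic order for which no family of $\theta m$ or more pairs is both monotone and planar.
\end{lemma}

\begin{proof}
Let $s = \lceil \theta m \rceil$ and choose the cyclic order at random. There are at most $2 \cdot 4^{m+1}$ monotone families of $s$ pairs. Fix one, and condition on the position of each $j_a$ and on the set of positions taken by the $i_a$. The $s!$ ways of placing the $i_a$ are equally likely, and at most $2s + 4^s$ of them are planar. So the expected number of monotone planar families is at most $2 \cdot 4^{m+1}(2s+4^s)/s!$, which tends to $0$.
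\end{proof}

Fix such an $m$ and such a cyclic order, with $\eps m \geq 2r+5$. Then fix $k$ so that $\eps k$ is an integer no smaller than $4r(m+1)$, and put
\[ \omega = \eps km + k + 1, \qquad b = 2km. \]

\subsection{The chain}
We use blocks $Y_0, \dots, Y_{8m+1}$, each satisfying Lemma \ref{lemma:rigid} for this $b$.
\begin{itemize}
\item The lower half of $Y_0$ has a ball, $\omega+1$ plain circles and $2m+2$ arches. The upper half of $Y_{8m+1}$ has a ball and two arches. Every other half-block has a face and just one plain circle.
\item For $1 \leq j \leq m$, the eight blocks $Y_{8j-7}, \dots, Y_{8j}$ belong to \emph{stage} $j$. The lower half of the fourth has $k$ arches and the upper half of the sixth has $k+1$ arches. The stage has no other arches.
\item In each stage, choose $k$ disjoint annuli in the upper face of the second block and $k+1$ in the lower face of the eighth block. Each family is to have connected complement. These annuli are \emph{slits}.
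\end{itemize}
Join the upper face of $Y_i$, less its slits, to the lower face of $Y_{i+1}$, less its slits, by a product $S_i \times I$. This determines the genus and the number of boundary circles of each face, and every $S_i$ has genus at least $\omega - k$. Call the resulting manifold $X$. From now on a stage includes the products between its blocks.

The boundary of $X$ consists of arches and slits, joined by annuli that run vertically along the chain. We call these annuli \emph{strands}. The gluing of $S_i \times I$ may permute the boundary circles in any way, so we can arrange the following pattern.

For $1 \leq j \leq m$ there is an annulus $K_j \subset \bdd X$ that rises from $Y_0$ to stage $j$, zigzags there through all $k+1$ upper arches and $k$ lower arches, and descends again to $Y_0$. There is an annulus $L_j$ that does the same with the slits of stage $j$ in place of its arches. Each of these contains $2k+2$ strands. Two more annuli $K_0$, $L_0$ rise to an arch of $Y_{8m+1}$ and descend again. Finally, the arches of $Y_0$ join $K_0, \dots, K_m$ end to end \emph{in the chosen cyclic order} to form a torus $K$, and join $L_0, \dots, L_m$ in the same cyclic order to form a torus $L$.

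Both tori are fibered by circles parallel to the $\bdd S_i$. Let $A = (\RR/\ZZ) \times [0,1]$ and define
\[ M = X \cup (A \times S^1). \]
Here $K$ is attached over $\RR/\ZZ \times \{0\}$ and $L$ over $\RR/\ZZ \times \{1\}$, fibers going to fibers, so that $K_j$ and $L_j$ lie over the same interval $I_j \subset \RR/\ZZ$. The direction of the fibers on $L$ is chosen to make $M$ orientable. Define $\tau$ to be the identity on $X$ and
\[ \tau(x,y,z) = (x+y,\,y,\,z) \quad \text{on } A \times S^1. \]
This is a Dehn twist along the torus $T = \{y = 1/2\}$. Let $N$ be obtained by cutting $M$ along $T$ and regluing by $-\mathrm{id}$. Then $N$ also has the form $X \cup (A \times S^1)$, but now $L_j$ lies over $-I_j$.

\subsection{Small splittings}
Let $\hat X$ be any orientable manifold obtained from $X$ by joining $K_j$ to $L_j$, for each $j$, by a \emph{band} $K_j \times [0,1]$, with fibers attached to fibers. The zigzag pattern reads the same from either end. So we may assume that each band matches strands with strands and, for $j \geq 1$, matches lower arches with lower slits and upper arches with upper slits. The boundary of $\hat X$ is a union of tori, made of the arches of $Y_0$ and the sides of the bands.

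\begin{lemma} \label{lemma:small}
$\hat X$ has a Heegaard splitting of genus $km + \omega + 10m + 4$ with all of $\bdd \hat X$ on one side.
\end{lemma}

\begin{proof}
Start with a collar of $\bdd \hat X$. One $0$-handle and $(\omega+1)+(2m+2)$ $1$-handles fill the lower half of $Y_0$. Now sweep up the chain. The frontier of the swept part is a horizontal surface in $X$, closed up by annuli that are unions of fibers in the bands.

When we reach a lower slit, add the solid torus in the band that runs from this slit almost to the matching arch. It is attached along a longitudinal annulus, so no handle is needed. When we reach that arch, its collar is absorbed by an isotopy and its $1$-handle is attached. Upper arches and slits are passed by the reverse process, which uses only $2$-handles. The top of the chain uses only $2$-handles and $3$-handles.

So after $Y_0$ we attach $km$ $1$-handles for the arches and $8m+1$ for the plain circles. In all, the $1$-handles outnumber the $0$-handles by $km+\omega+10m+3$. Since $\bdd \hat X$ consists of tori, the genus is one more than this.
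\end{proof}

Our choice of constants gives $k + 11m + 6 \leq \eps km$, and so
\begin{equation} \label{eq:upper}
(km + \omega + 10m + 4) + (m+1) \ \leq\ (1+2\eps)km.
\end{equation}
Taking the bands $I_j \times [0,1] \times S^1$ exhibits $M$ as a Dehn filling of some $\hat X$. Hence $g(M) \leq (1+2\eps)km$.

\section{Thin levels: first consequences} \label{sect:thin}

Let $Z$ be either $M$ or $N$, and let $W = (A \times S^1) \cup \bigcup_i (S_i \times I)$ be the complement of the blocks. An innermost disk and outermost arc argument with the annuli $\bdd S_i \times I$ shows that $W$ is irreducible, and that $\bdd W$ and $T$ are incompressible in it. By Lemma \ref{lemma:rigid}, $Z$ is therefore irreducible, and $T$ and each $\bdd Y_i$ are incompressible in $Z$. Each $\bdd Y_i$ is connected.

\begin{defin}
A closed surface in $Z$ is in \emph{standard position} if
\begin{itemize}
\item it misses the blocks,
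\item it meets each $S_i \times I$ in horizontal copies of $S_i$, called \emph{sheets}, and
\item it meets $A \times S^1$ in $\lambda \times S^1$, where $\lambda \subset A$ is a union of arcs and essential circles.
\end{itemize}
An arc of $\lambda$ that joins $K_j$ to $L_j$, for some $j \geq 1$, is a \emph{tie} at stage $j$.
\end{defin}

Here and below, a subset of $\bdd X$ that is a union of fibers is identified with its image in $\bdd A$.

\begin{lemma} \label{lemma:standard}
A closed incompressible surface whose components have genus between $1$ and $b$ can be isotoped into standard position.
\end{lemma}

\begin{proof}
Make it meet the surfaces $\bdd Y_i$ in essential circles. Its pieces in the blocks are then incompressible and have $\chi \geq -2b$. They are $\bdd$-parallel by Lemma \ref{lemma:rigid}, and can be pushed out, innermost first.

In $W$, minimize the intersection with the annuli $\bdd S_i \times I$. An incompressible piece in $S_i \times I$ is then a sheet, by Waldhausen \cite[Proposition 3.1]{Wa}. An incompressible piece in $A \times S^1$ has fibers for boundary, so it is isotopic to a vertical annulus or torus.
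\end{proof}

\begin{lemma} \label{lemma:two}
Let $\calH$ be tight, with $g(\calH) \leq b$ and with thin levels in standard position. Then no chamber contains three blocks.
\end{lemma}

\begin{proof}
Let $H$ be the thick level of a chamber $R$. Apply Theorem \ref{thm:index} to the union $F$ of the boundaries of the blocks in $R$. The disk complex of $H - \eta(F)$ is the join of the disk complexes of its parts in the various components of $R - \eta(F)$. A join of three non-empty complexes is simply connected, whereas the index is at most $2$. So $H \cap Y$ is compressible for at most two blocks $Y \subset R$.

Suppose $H \cap Y$ is incompressible. The boundary circles of its non-disk components are non-trivial in $\pi_1(Y)$, hence in $\pi_1(Z)$, hence in $H$. So every component has $\chi \geq \chi(H) \geq -2b$ and is $\bdd$-parallel. Then $H$ can be isotoped off $Y$, and $Y$ lies in the interior of a compression body. This is impossible. A closed connected incompressible surface in a compression body is parallel to a component of the negative boundary and so does not bound, but $\bdd Y$ does.
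\end{proof}

In $M$, a tie at stage $j$ lifts to an arc in $\tilde A = \RR \times [0,1]$ from $\tilde I_j \times \{0\}$ to $(\tilde I_j + n) \times \{1\}$, where $\tilde I_j$ is a lift of $I_j$. Call $n$ the \emph{offset} of the tie. The twist $\tau$ preserves standard position and raises every offset by $1$.

If ties at different stages have different offsets, then they have lifts whose endpoints occur in opposite orders on the two edges of $\tilde A$. So the ties cross. The next lemma shows that isotopy cannot remove this crossing.

\begin{lemma} \label{lemma:cross}
Let $F, F' \subset M$ be connected incompressible surfaces of genus at most $b$, each in standard position. Suppose they have ties at different stages with different offsets. Then $F$ and $F'$ cannot be isotoped to be disjoint.
\end{lemma}

\begin{proof}
In the universal cover $\tilde M$, let $\tilde A \times \RR$ be a component of the preimage of $A \times S^1$. Take lifts $\alpha, \alpha' \subset \tilde A$ of the ties as above, and let $\tilde F, \tilde F'$ be the lifts of $F, F'$ that contain $\alpha \times \RR$ and $\alpha' \times \RR$. They are planes, and each separates $\tilde M$.

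The plane $\tilde F$ meets $\tilde A \times \RR$ only in $\alpha \times \RR$. For a second strip would also be invariant under the deck transformation $h$ given by the fiber. The two strips would then give parallel annuli in the open annulus $\tilde F/\langle h \rangle$. Between these would lie a compact $\pi_1$-injective cover of a sheet, which is absurd since sheets have negative Euler characteristic. The same holds for $\tilde F'$.

The four endpoints of $\alpha$ and $\alpha'$ cut $\bdd \tilde A$ into intervals. Since the stages differ, each interval contains a lift of an arch of $Y_0$. Thus for each of the four choices of a side of $\tilde F$ and a side of $\tilde F'$, some lift $\tilde Y_0$ of $Y_0$ lies on both chosen sides.

No such $\tilde Y_0$ lies within bounded distance of $\tilde F$. If it did, a finite index subgroup of $\pi_1(Y_0)$ would lie in the surface group $\pi_1(F)$. But $\pi_1(\bdd Y_0)$ is a closed surface group of infinite index in $\pi_1(Y_0)$, because $Y_0$ is not an $I$-bundle, and infinite index subgroups of surface groups are free. Again the same holds for $\tilde F'$.

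Now suppose $F$ and $F'$ are isotoped to be disjoint. By Lemma \ref{lemma:standard} we may assume that afterwards they still miss $Y_0$. The lifted isotopies move points a bounded distance, so each $\tilde Y_0$ is on the same side of each plane as before. But for two disjoint planes, one of the four choices of sides has empty intersection.
\end{proof}

\section{Counting handles} \label{sect:count}

Throughout this section and the next, $\calH$ is a tight generalized splitting of $Z$ with $g(\calH) \leq b$. Its thin levels are in standard position and meet $A \times S^1$ in $\lambda \times S^1$.

The sheets cut $X$ into a linear sequence of \emph{cells}, and $\lambda$ cuts $A$ into \emph{regions}. Each cell or region inherits a height and a subset $\bdd_-$ of its boundary from its chamber. Adjacent cells have different heights. By Lemma \ref{lemma:two}, a cell contains at most two blocks.

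A cell is a \emph{peak} if it is higher than all its neighbors and a \emph{pit} if it is lower than all of them. Peaks and pits are called \emph{turns}; they include the two end cells. Likewise, a region is \emph{maximal} or \emph{minimal} if it is higher or lower than all adjacent regions.

A stage is \emph{straight} if it meets no turn. Heights are strictly monotone along a straight stage, so its sheets belong to distinct thin levels. In each straight stage $j$ choose a sheet $\sigma_j$ between the fourth and sixth blocks; there is one by Lemma \ref{lemma:two}. It crosses $K_j$ at $2k+2$ points of $\bdd A$. Between consecutive points lies a single arch of the stage.

\begin{defin}
An arc of $\lambda$ is a \emph{returning arc} of the straight stage $j$ if both its ends lie in $\sigma_j \cap K_j$ and it is parallel in $A$ to a subinterval of $K_j$.
\end{defin}

\begin{prop} \label{prop:count}
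If there are $p$ peaks, $s$ straight stages and $e$ returning arcs, then
\[ g(\calH) - 1 \ \geq\ \eps km \cdot p + (k-4)s + e. \]
\end{prop}

\begin{proof}
In this proof every space is understood to be cut along the thin levels, and its homology is taken relative to $\bdd_-$. Thus $h_q(Z)$ means $\sum_R h_q(R,\bdd_-R)$, while $h_q(X)$ is a sum over cells and $h_q(A)$ is a sum over regions. Let $P = \bdd X$, which is cut into annuli.

Consider the Mayer--Vietoris sequence of $Z = X \cup_P (A \times S^1)$, and let $\kappa$ be the dimension of the kernel of
\begin{equation} \label{eq:mv}
H_1(P) \longrightarrow H_1(X) \oplus H_1(A \times S^1).
\end{equation}
We have $H_3(X) = 0$, and $h_2(A \times S^1) - h_3(A \times S^1) = h_1(A)$ by the K\"unneth formula. So
\[ h_2(Z) - h_3(Z) = \big( h_2(X) - h_2(P) \big) + h_1(A) + \kappa. \]
The relative Euler characteristics of the regions add up to the Euler characteristic of an annulus, which is $0$. So $h_1(A) \geq h_0(A)$, and $h_0(A)$ is the number $\mu$ of minimal regions. By \eqref{eq:morse},
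\begin{equation} \label{eq:count}
g(\calH) - 1 \ \geq\ \big( h_2(X) - h_2(P) \big) + \mu + \kappa.
\end{equation}

\textbf{Claim 1:} $h_2(X) - h_2(P) \geq \eps km \cdot p$.

We work one cell $C$ at a time. If $C$ is not a peak, then $\bdd C$ contains a sheet that is not in $\bdd_-C$. So $H_3(C, \bdd_-C \cup (P \cap C)) = 0$, and $H_2(P \cap C)$ injects into $H_2(C)$.

If $C$ is a peak, let $\bdd_-C$ have $2n$ boundary circles. Then $P \cap C$ consists of $n$ annuli and $h_2(P \cap C) = n$. Also
\[ h_2(C) \ \geq\ \chi(C,\bdd_-C) \ =\ -\tfrac12 \chi(\bdd_-C) \ \geq\ (\omega-k-1) + n. \]
Since $\omega - k - 1 = \eps km$, the claim follows.

\medskip
Let $\Delta \subset A$ be the union of the disks cut off by returning arcs. Suppose that $\Delta$ contains $\mu_-$ minimal regions and $\mu_+$ maximal regions.

\medskip
\textbf{Claim 2:} $\mu_- + \mu_+ \geq e$.

The returning arcs divide $\Delta$ into $e$ subdisks. Each is bounded by returning arcs of one stage $j$ and by intervals of $K_j$ between consecutive points of $\sigma_j$. At consecutive points $K_j$ crosses $\sigma_j$ in opposite directions. So the returning arcs around a subdisk are co-oriented all inward or all outward. In the first case a highest region of the subdisk is maximal. In the second a lowest region is minimal.

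\medskip
\textbf{Claim 3:} $\mu + \kappa \geq (k-4)s + \mu_- + \mu_+$.

Consider a straight stage. If height increases along it, let $C$ be the cell containing its second block and $C'$ the cell containing its sixth. If height decreases, use the eighth and fourth blocks instead. Each of $C$, $C'$ contains at most one other block, and that block has neither arches nor slits. In $C'$ the arches lie on the side away from $\bdd_-$, so they contribute only $2$-handles. Thus each of the two cells is built from a collar of $\bdd_-$ with at most two $1$-handles, and
\[ h_1(C) \leq 2, \qquad h_1(C') \leq 2. \]

We now list classes in $H_1(P)$. First, $C$ contains at least $k$ slits. Each lies in its own annulus of $P$, and that annulus misses $\bdd_-$. Take the cores of $k$ of these slits in each straight stage.

Second, let $Q \subset \Delta$ be a maximal region. The arcs of $Q \cap \bdd A$ have both ends in $\bdd_-$, so they run over arches of a cell $C'$. Take the sum of these arcs, placed in $A \times \{\text{point}\}$.

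These $ks + \mu_+$ classes are non-zero and are supported in disjoint sets of annuli, so they are independent. We estimate the rank of \eqref{eq:mv} on their span. Their images in $H_1(X)$ lie in the groups $H_1(C)$ and $H_1(C')$, of total dimension at most $4s$. In $H_1(A \times S^1)$, a class of the second kind is zero, since it bounds $Q \times \{\text{point}\}$. A class of the first kind becomes the fiber over the adjacent region, and this is zero unless that region is minimal. The region meets $L$, so it is not in $\Delta$. Hence the rank is at most $4s + (\mu - \mu_-)$, which proves the claim.

\medskip
The proposition follows from \eqref{eq:count} and the three claims.
\end{proof}

\section{Finding ties} \label{sect:ties}

\begin{prop} \label{prop:ties}
If $g(\calH) \leq (2-6\eps)km$, then the thin levels of $\calH$ have ties at three or more stages.
\end{prop}

\begin{proof}
By Proposition \ref{prop:count} there are at most $2/\eps$ peaks. Peaks and pits alternate, so there are at most $r+1$ turns. They divide the sheets into at most $r$ \emph{runs}, and height is strictly monotone along each run. So a thin level contains at most one sheet from each run. A turn meets at most two stages, so all but $2r+2$ stages are straight.

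Let $j$ be a straight stage. Follow the arc of $\lambda$ that leaves one of the $2k+2$ points of $\sigma_j \cap K_j$. It ends on some $K_i$ or $L_i$, at a sheet $\sigma'$ in the same thin level as $\sigma_j$. Call the point \emph{distant} if $i=0$ or if $\sigma'$ is not in stage $i$. Call it \emph{stray} if $i \neq j$ and $\sigma'$ is in stage $i$.

A sheet outside stage $i$ crosses each of $K_i$ and $L_i$ at most twice, and there are at most $r$ possibilities for $\sigma'$. So stage $j$ has at most $4r(m+1) \leq \eps k$ distant points.

\medskip
\textbf{Claim:} At most $\eps m$ straight stages have more than $\eps k$ stray points.

Suppose otherwise. For each such $j$, choose a sheet $\sigma'_j$ and one of the tori $K$, $L$ so that at least $\eps k/2r$ of its stray arcs end on that sheet and that torus. Let $i(j) \neq j$ be the stage containing $\sigma'_j$. Keep only these arcs, and keep only the stages $j$ that chose the more popular torus.

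For a fixed $i$, consider the bipartite graph with a vertex for each $K_j$ with $i(j)=i$, a vertex for each of the $2k+2$ strands of $K_i$ (or $L_i$), and the retained arcs as edges. It is planar, because the arcs are disjoint in $A$. It is simple, because $\sigma'_j$ crosses a strand at most once. So it has at most $2(m+2k+2) \leq 8k$ edges. Therefore $i(j)=i$ for at most $16r/\eps$ values of $j$.

Now pass to a subfamily in which all the $\sigma_j$ lie in one run, all the $\sigma'_j$ lie in one run, and the $i(j)$ are distinct. The map $j \mapsto i(j)$ is then injective and has no fixed points, so we can keep a third of the pairs $(j,i(j))$ and have all their entries distinct. The number of pairs that remain is at least
\[ \eps m \cdot \frac12 \cdot \frac1{r^2} \cdot \frac{\eps}{16r} \cdot \frac13 \ =\ \theta m. \]

This family is monotone. Indeed $\sigma_j$ and $\sigma'_j$ have the same chamber below them, and height is strictly monotone along both runs. The family is also planar, because its pairs are joined by disjoint arcs in $A$, all running from $K$ to $K$ or all from $K$ to $L$. This contradicts Lemma \ref{lemma:scramble} and proves the claim.

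\medskip
An arc from a point that is neither distant nor stray is either a tie or has both ends in $\sigma_j \cap K_j$. In the latter case it is a returning arc, unless it is parallel to an interval of $K$ that contains every other $K_i$. Arcs of this exceptional type from two different stages would cross, so at most one stage has them.

Suppose at most two stages have ties. Discard those, the stages that are not straight, the stage with exceptional arcs, and the stages counted in the claim. Since $2r+5 \leq \eps m$, at least $(1-2\eps)m$ stages remain. Each has at least $(2k+2-2\eps k)/2 \geq (1-\eps)k$ returning arcs. Proposition \ref{prop:count} now gives
\begin{align*}
g(\calH) &> (1-2\eps)m\,\big(k-4+(1-\eps)k\big) \\
&\geq (1-2\eps)(2-2\eps)km \ >\ (2-6\eps)km,
\end{align*}
contrary to hypothesis.
\end{proof}

\section{Conclusion} \label{sect:final}

Given $\delta$, choose $\eps$ so that $(2-\delta)(1+2\eps) \leq 2-6\eps$.

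\begin{proof}[Proof of Theorem \ref{thm:twist}]
Let $H \subset M$ have genus at most $(2-\delta)g(M)$, and hence at most $(2-6\eps)km$. It suffices to show that if $\tau^n(H)$ is isotopic to $H$ then $n=0$. Replacing $n$ by $2n$, we may assume that the isotopy preserves sides.

Weakly reduce $H$ to $\calH$ as in Theorem \ref{thm:sog}(1). By Theorem \ref{thm:sog}(2), there is a sequence of tight splittings $\calH_i$ from $\calH$ to $\tau^n(\calH)$, all of genus at most $(2-6\eps)km$. Put the thin levels of each in standard position, using for the last the image under $\tau^n$ of the position of the first.

By Proposition \ref{prop:ties}, each $\calH_i$ has ties at three or more stages. These ties are disjoint, so they all have the same offset $n_i$. The splittings $\calH_i$ and $\calH_{i+1}$ have a common weak reduction, in which the thin levels of both survive. So any thin level of one can be isotoped off any thin level of the other. Choose a tie of each, at different stages. Lemma \ref{lemma:cross} shows that $n_i = n_{i+1}$.

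Thus $\calH$ and $\tau^n(\calH)$ have the same offset. But $\tau^n$ raises offsets by $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:double}]
In $N$, the $K_j$ and the $L_j$ occur in opposite cyclic orders on the two boundary circles of $A$. So there cannot be disjoint ties at three stages. By Theorem \ref{thm:sog}(1) and Proposition \ref{prop:ties},
\[ g(N) > (2-6\eps)km. \]
We saw that $g(M) \leq (1+2\eps)km$, and this proves (2).

For (1), write $N = X \cup (A \times S^1)$. Start with a collar of $\bdd A$ in $A$. For each $j$, attach an abstract rectangle that joins the interval of $K_j$ to the interval of $L_j$, respecting orientations. Cap the new boundary circles with disks. The result is a connected oriented surface $A'$ with $\bdd A' = \bdd A$. Put
\[ M' = X \cup (A' \times S^1). \]
This is a Dehn filling of some $\hat X$, so $g(M') \leq (1+2\eps)km$ by Lemma \ref{lemma:small} and \eqref{eq:upper}. Pinching the handles of $A'$ gives a degree one map $A' \to A$ that is the identity on the boundary. It induces a degree one map $M' \to N$.

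For (3), form $N^\circ$ in the same way as $N$, but glue $X$ to $A \times S^1$ only along the annuli $K_j$ and $L_j$. Then $N$ is a Dehn filling of $N^\circ$, so $g(N^\circ) \geq g(N)$. To obtain $M^\circ$, reattach each $L_j$ over $I_j$ instead of $-I_j$, by a translation in $\RR/\ZZ$. The old and new attaching maps are homotopic in $A \times S^1$, so $M^\circ$ and $N^\circ$ are homotopy equivalent.

Now $M^\circ$ is obtained from some $\hat X$ by attaching $m+1$ copies of $(\text{annulus}) \times I$ along their ends. Starting from a collar of $\bdd M^\circ$, each copy is filled by one $1$-handle and one $2$-handle, and we can then continue as in Lemma \ref{lemma:small}. By \eqref{eq:upper}, $g(M^\circ) \leq (1+2\eps)km$.

Finally, each of $M'$, $M^\circ$, $N^\circ$ is the union of $X$ and a circle bundle over a surface other than a disk, glued along incompressible tori. So each is irreducible, and its boundary, if any, consists of incompressible tori.
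\end{proof}

\section{The picture in the annulus} \label{sect:picture}

Here is the idea behind the counting; nothing above depends on this description. The arches of a stage force about $k$ handles. Taken alone, the slits of the stage would force about $k$ more. When a band joins $K_j$ to $L_j$, one set of handles meets both needs. Sharing of this kind across an annulus or torus is what makes genus drop in \cite{Mo} and \cite{SW}.

The rest of the construction makes the sharing rigid. The blocks force the stages to be swept one after another. The large genus $\omega$ makes it costly to reverse the direction of the sweep. The scrambled cyclic order then leaves a typical $K_j$ with no partner other than $L_j$.

So an efficient splitting draws about $m$ disjoint bands across the annulus $A$. A band can be erased at the price of $k$ stabilizations, but it cannot be redrawn with a new offset while any other band remains. To undo the twist, all the bands must be absent at the same moment, and at that moment the genus has doubled. In $N$ the bands cannot be drawn disjointly in the first place. A few handles added to $A$ let them pass one another, and pinching those handles is the degree one map.

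\end{document}
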